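# Tight Prophet and Secretary Bounds for Subadditive Objectives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rubinstein and Singla gave $O(\log n\log^2 r)$-competitive algorithms for the prophet and secretary problems with a monotone subadditive objective and a downward-closed constraint of rank $r$. We improve both bounds to optimal ones, without assuming monotonicity. For the prophet problem the optimal ratio is $\Theta(L\log(1+r/L))$ for every $1\le r\le n$, where $L=\Theta(\log n/\log\log n)$. For the secretary problem the optimal ratio in terms of $n$ is $\Theta(\log n)$. In both cases the worst subadditive objective is no harder than the worst additive one, up to a constant factor.

## 1. Introduction

Throughout, $f$ is a nonnegative set function with $f(A\cup B)\le f(A)+f(B)$ for all $A,B$. It need not be monotone. We assume $f(\emptyset)=0$. This costs at most a factor 2: reset $f(\emptyset)$ to $0$, and with probability $1/2$ select nothing. The feasible sets form a downward-closed family $\mathcal F$, and each has size at most $r$. We use the two models of [RS17].

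**Prophet problem.** On day $i=1,\dots,n$, an item $X_i$ is drawn independently from a known distribution on a finite set $U_i$. The $U_i$ are disjoint, $f$ is a known function on subsets of $U=\bigcup_i U_i$, and $\mathcal F\subseteq 2^{[n]}$ is known. The algorithm irrevocably accepts or rejects each item, keeping the set of accepted days in $\mathcal F$. The benchmark is $\mathrm{OPT}=\mathbb E\max_{I\in\mathcal F}f(\{X_i:i\in I\})$.

**Secretary problem.** The elements of an $n$-element set $N$ arrive in uniformly random order. The algorithm knows only $n$ in advance. It sees which sets of arrived elements are feasible, and their values. It irrevocably accepts or rejects each arrival, keeping its accepted set feasible. The benchmark is $\mathrm{OPT}=\max_{T\in\mathcal F}f(T)$.

An algorithm with output $W$ is $\alpha$-competitive if $\mathbb Ef(W)\ge\mathrm{OPT}/\alpha$. As in the subadditive results of [RS17], running time is unrestricted. For $n\ge2$ put
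$$L=\frac{\ln n}{\ln(1+\ln n)}\ \ge 1 .$$

### Previous results

Rubinstein [R16] proved $O(\log n\log r)$ for additive objectives in both models. Rubinstein and Singla [RS17, Theorems 1.2 and 1.3] proved $O(\log n\log^2r)$ for monotone subadditive objectives in both models. Their submodular matroid prophet inequality already has a constant ratio, later improved in [CL21], and we do not consider it here.

In [RS26] the same authors proved an $\Omega(L^2)$ lower bound for additive prophets. They also gave an $O(\log n)$ secretary algorithm for XOS objectives, that is, maxima of additive functions. With the logarithmic approximation of subadditive functions by XOS functions [D07], this gives $O(\log n\log r)$ for subadditive secretaries.

Zhang [Z26] settled the additive problems in terms of $n$. He proved $O(L\log(r+1))$ and $\Omega(\log^2n/\log\log n)$ for prophets, and $\Omega(\log n)$ for secretaries.

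To my knowledge, the best previous bounds for subadditive objectives are therefore as follows.

| Model | Previous upper bound | Previous lower bound | This paper |
|---|---|---|---|
| Prophet | $O(\log n\log^2 r)$ [RS17] | $\Omega(L\log n)$ for large $r$ [Z26] | $\Theta(L\log(1+r/L))$ |
| Secretary | $O(\log n\log r)$ [RS26, D07] | $\Omega(\log n)$ [Z26] | $\Theta(\log n)$ |

### New results

**Theorem 1.**

(a) Every subadditive prophet instance has a deterministic algorithm with competitive ratio at most $4+10L\ln(1+r/L)$.

(b) For all sufficiently large $n$ and all $1\le r\le n$, there is an additive instance on which every algorithm has ratio $\Omega(L\ln(1+r/L))$.

In particular, the optimal ratio in terms of $n$ is $\Theta(\log^2 n/\log\log n)$. The previous upper bound was $O(\log^3n)$.

**Theorem 2.** The subadditive secretary problem has a randomized $O(\log n)$-competitive algorithm.

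Theorem 2 is optimal by Zhang's $\Omega(\log n)$ lower bound for additive objectives.

### Ideas and credit

Theorem 1(a) combines two known tools. The first is the demand curve under a uniform price [D07, BBM08], which we use to merge the two factors of $\log r$ in [RS17]. The second is Zhang's moment generating function argument, which we extend to items with arbitrarily many outcomes. Theorem 1(b) adapts the layered code constructions of [RS26, Z26], built on the example of [BIK07], to every rank.

Theorem 2 is the main technical contribution. The logarithmic gap between subadditive and XOS functions cannot be removed pointwise. We show that it disappears for sets obtained by *sparse adaptive sampling* (Lemma 5). We then construct an online algorithm whose output has exactly the law of such a sample (Lemmas 7 and 8). Handling weight classes in decreasing order, in separate phases, is the "big decisions first" principle of [RS26]. Designing the law of the accepted set first and implementing it afterwards also appears in recent work on matroid secretaries [B+26, A+26].

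We use two classical facts:

- For independent nonnegative values, some deterministic stopping rule earns at least half the expected maximum [KS77].
- In random order, some rule selects the largest value with probability at least $1/e$ [Dy63].

## 2. The prophet upper bound

For $\theta>0$, call a set $S$ *$\theta$-supported* if $f(A)\ge\theta|A|$ for every $A\subseteq S$. This property is downward closed. Let $k_\theta(T)$ be the largest size of a $\theta$-supported subset of $T$.

**Lemma 3.** $f(T)\le\int_0^\infty k_\theta(T)\,d\theta$.

*Proof.* The function $u(\theta)=\max_{S\subseteq T}(f(S)-\theta|S|)$ is continuous and piecewise linear. It satisfies $u(0)\ge f(T)$ and vanishes for large $\theta$. If $S$ attains the maximum and $A\subseteq S$, then
$$\theta|A|\le f(S)-f(S\setminus A)\le f(A).$$
So $S$ is $\theta$-supported, and $-u'(\theta)=|S|\le k_\theta(T)$ wherever $u$ is differentiable. Integrate. ∎

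**Lemma 4.** Let $\mathcal G$ be a nonempty downward-closed family of subsets of $U$. Let $K$ be the largest size of a member of $\mathcal G$ contained in $\{X_1,\dots,X_n\}$. Some deterministic online algorithm selects $W\in\mathcal G$ with
$$\mathbb EK\le L\,(\mathbb E|W|+1).$$

*Proof.* Put $z=1+\ln n$. For $W\subseteq U_1\cup\dots\cup U_i$, define
$$K_i(W)=\max\{|S|:S\subseteq\{X_{i+1},\dots,X_n\},\ W\cup S\in\mathcal G\},\qquad M_i(W)=\mathbb E\,z^{K_i(W)}.$$
If $W\notin\mathcal G$, set $K_i(W)=-\infty$ and $M_i(W)=0$.

Suppose the algorithm holds $W\in\mathcal G$ before day $i$. For $x\in U_i$ let
$$\rho(x)=M_i(W+x)/M_i(W).$$
Downward closure gives $K_i(W+x)\le K_i(W)$, so $\rho(x)\in[0,1]$. The algorithm accepts $X_i$ exactly when $\rho(X_i)\ge1/n$. This keeps its set in $\mathcal G$.

We have $K_{i-1}(W)=\max\{K_i(W),\,1+K_i(W+X_i)\}$. The second term is strictly larger only if $K_i(W+X_i)=K_i(W)$. Hence
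$$z^{K_{i-1}(W)}\le z^{K_i(W)}+(z-1)z^{K_i(W+X_i)}.$$
Taking expectations and logarithms gives
$$\ln M_{i-1}(W)\le\ln M_i(W)+\ln n\cdot\mathbb E\rho(X_i).\tag{1}$$

Let $W_i$ be the set held after day $i$, and let $\Psi_i=|W_i|\ln n+\ln M_i(W_i)$. By the acceptance rule,
$$\Psi_i=|W|\ln n+\ln M_i(W)+\max\{0,\ln(n\rho(X_i))\}.$$
For $\rho\in[0,1]$ we have $\max\{0,\ln(n\rho)\}\ge(\rho-1/n)\ln n$. This is trivial for $\rho\le 1/n$ and follows from concavity on $[1/n,1]$. With (1), it gives $\mathbb E\Psi_i\ge\mathbb E\Psi_{i-1}-(\ln n)/n$. Summing over $i$ and using Jensen's inequality,
$$\ln n\cdot\mathbb E|W_n|=\mathbb E\Psi_n\ge\ln\mathbb Ez^K-\ln n\ge\ln z\cdot\mathbb EK-\ln n.\qquad∎$$

**Proof of Theorem 1(a).** Let $\mathcal G_\theta$ consist of the $\theta$-supported sets that have at most one item from each day and whose set of days is feasible. Let $K_\theta$ be the corresponding variable $K$ of Lemma 4. By Lemma 3,
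$$\mathrm{OPT}\le\int_0^\infty\mathbb EK_\theta\,d\theta .$$

Put $v_i=f(\{X_i\})$ if $\{i\}\in\mathcal F$, and $v_i=0$ otherwise. Consider the classical single-choice rule for the $v_i$, together with the algorithms of Lemma 4 for the finitely many distinct families $\mathcal G_\theta$. Run the one with the largest expected value, and call that value $V$. Then $\mathbb E\max_iv_i\le2V$. If $V=0$, subadditivity gives $\mathrm{OPT}=0$, so assume $V>0$.

*Prices $\theta\le4V$.* Every $W\in\mathcal G_\theta$ has $f(W)\ge\theta|W|$. Lemma 4 therefore gives $\mathbb EK_\theta\le L(V/\theta+1)\le5LV/\theta$. Also $K_\theta\le r$. Since $\min(a,b)\le2/(a^{-1}+b^{-1})$,
$$\int_0^{4V}\mathbb EK_\theta\,d\theta\le\int_0^{4V}\frac{2\,d\theta}{1/r+\theta/(5LV)}\le10LV\ln(1+r/L).$$

*Prices $\theta>4V$.* Markov's inequality gives $\Pr[\max_iv_i\ge\theta]\le1/2$. Splitting according to the first index with $v_i\ge\theta$ and using independence,
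$$\Pr[\max_iv_i\ge\theta]\ge\tfrac12\sum_i\Pr[v_i\ge\theta]\ge\tfrac12\,\mathbb EK_\theta .$$
So $\int_{4V}^\infty\mathbb EK_\theta\,d\theta\le2\,\mathbb E\max_iv_i\le4V$. Adding the two ranges proves the claim. ∎

## 3. A matching lower bound for every rank

We prove Theorem 1(b). Let $n$ be large, and set
$$Q=\lfloor n^{1/6}\rfloor,\qquad g=\min\{r,\lfloor L/20\rfloor\},\qquad J=\big\lfloor\log_4\min\{Q,\,1+3r/g\}\big\rfloor\ge1 .$$
If $g=r$, then $gJ\ge r\ge L\ln(1+r/L)$. Otherwise $g=\Omega(L)$ and $J=\Omega(\ln(1+r/L))$, because $r\le n$. So it suffices to force a ratio of $gJ/8$.

**Messages and tags.** There are $J$ levels, and level $j$ has $d_j=4^{j-1}$ blocks. A *message* is $y=(y^1,\dots,y^J)$ with $y^j\in[Q]^{d_j}$.

We use the greedy coding bound. If $\ell\ge(ed/a)M^{1/a}$, there are $M$ words in $[\ell]^d$ any two of which agree in fewer than $a$ positions. Indeed, each chosen word excludes at most $\binom da\ell^{d-a}\le \ell^d/M$ words.

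Let $s_0=\lceil\log_2J\rceil$. For each $j$ and each $1\le s\le\min(s_0,j-1)$, encode the prefix $(y^1,\dots,y^{j-s})$ by such a code with $d=d_j$ and $a=2^{-s}d_j$. There are at most $Q^{2d_j4^{-s}}$ prefixes, so an alphabet of size at most $2^{s+2}Q^{2^{1-s}}$ suffices.

The *tag* $\tau_{j,b}(y)$ of block $b$ in level $j$ is the tuple of the $b$-th symbols of these codewords. In level 1 it is the empty tuple. Tags have three properties.

1. The tags in level $j$ depend only on $y^1,\dots,y^{j-1}$.
2. A tag has at most $2^{O(s_0^2)}Q^2\le Q^3$ possible values, since $s_0=O(\log\log n)$.
3. If $y,y'$ differ in their first $i$ components and $j>i$, their tags agree in at most $2^{-\min(j-i,s_0)}d_j$ blocks of level $j$.

**The instance.** For each block $(j,b)$, each possible tag $\tau$ and each $c\in[Q]$, create a *group* $(j,b,\tau,c)$ of $g$ items. There are $(4^J-1)/3\le Q$ blocks, hence at most $Q^5g\le n$ items. Pad to $n$ with infeasible items.

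An item in level $j$ has weight $1/(gd_j)$. Independently, each item is *active* with probability $q=1/(gJ)$. Its value is its weight if it is active and $0$ otherwise. The objective is additive.

Let $S(y)$ be the union of the groups $(j,b,\tau_{j,b}(y),y^j_b)$ over all blocks. The feasible sets are the subsets of the sets $S(y)$. Each $S(y)$ has total weight $J$ and size $g(4^J-1)/3\le r$. The levels arrive in the order $J,J-1,\dots,1$.

**The prophet earns at least $J/2$.** Since $gJ\le\ln^2n$ and $g\le L/20$, we have $q^{-g}\le n^{1/10}\le Q$. Choose $y^1,y^2,\dots$ in turn. When $y^j$ is chosen, the tags in level $j$ are fixed and independent of the values in level $j$. Each block then offers $Q$ groups, and one of them is fully active with probability $1-(1-q^g)^Q\ge1/2$. So each level contributes at least $1/2$ in expectation.

**An online algorithm earns at most $4/g$.** Call $y$ *consistent* at a given time if $S(y)$ contains all items accepted so far. Call an arriving item *forced* if it lies in $S(y)$ for every currently consistent $y$.

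A message that is consistent at the end was consistent throughout. So the forced items have total weight at most $J$. Whether an item is forced is determined before its value is seen. Their expected total value is therefore at most $qJ=1/g$.

Call the other accepted items *free*. A block contains at most one free item, because the first acceptance in a block fixes its group. If there are free items, let $i$ be the smallest level containing one. When that item arrived, there were consistent messages $y,y'$ such that it lay in $S(y)$ but not in $S(y')$. By property 1, they differ in their first $i$ components.

All levels $j>i$ had finished by then. So all acceptances in those levels lie in blocks where the tags of $y$ and $y'$ agree. By property 3, the free items have total weight at most
$$\frac1g\Big(1+\sum_{j>i}2^{-\min(j-i,s_0)}\Big)\le\frac1g\,(2+J2^{-s_0})\le\frac3g .$$
The ratio is thus at least $gJ/8$. ∎

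## 4. Additive weights for sparse adaptive samples

Consider the following way to generate a random subset $W$ of a finite set $T$. Start with $W=\emptyset$, draw any auxiliary randomness, and perform a bounded number of *trials*. In each trial:

- choose $x\in T\setminus W$ and a bias $b\in[0,1)$, as a function of the auxiliary randomness and the earlier outcomes;
- toss a fresh coin, and add $x$ to $W$ with probability $b$.

The *load* $\lambda_x$ is the sum of the biases of all trials on $x$. Note that $\mathbb E\lambda_x=\Pr[x\in W]$. A random set is **$p$-diffuse** if its law can be generated in this way with $\lambda_x\le p$ always, for every $x$.

**Lemma 5.** Let $n\ge4$, $|T|\le n$ and $p=1/\ln n$. For every subadditive $f$ on $T$ there are weights $0\le w_x\le f(\{x\})$ such that $w(T)\ge f(T)/24$ and
$$\mathbb Ef(W)\ge\mathbb E\,w(W)\qquad\text{for every $p$-diffuse }W\subseteq T.$$

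*Proof.* Replace $f(S)$ by $\min\{f(S'):S\subseteq S'\subseteq T\}$. The new function is monotone and subadditive, is at most $f$, and has the same value on $T$. So we may assume that $f$ is monotone.

We first prove a covering inequality. Let $W_1,\dots,W_k$ be $p$-diffuse, and let $y_i\ge0$ satisfy $\sum_iy_i\Pr[x\in W_i]\ge1$ for every $x\in T$. We claim that
$$f(T)\le24\sum_iy_i\,\mathbb Ef(W_i).\tag{2}$$

Independently for each $i$, take a $\mathrm{Poisson}(6y_i)$ number of independent copies of the process generating $W_i$. Run all copies one after another. Let $\Lambda_x$ be their total load on $x$, and let $\lambda_{x,i}$ denote the load of one copy of process $i$. Since $1-\exp(-u)\ge u/2$ on $[0,1]$,
$$\mathbb E\exp(-\Lambda_x/p)=\exp\Big(-6\sum_iy_i\,\mathbb E\big[1-\exp(-\lambda_{x,i}/p)\big]\Big)\le\exp(-3/p).$$
Hence $\Pr[\Lambda_x<1]\le\exp(-2/p)=n^{-2}$. The event $\mathcal E$ that $\Lambda_x\ge1$ for all $x$ therefore has probability at least $3/4$.

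We now realize the coins in a particular way. Give each $x$ an independent uniform $\xi_x\in[0,1]$ and a counter $s_x$, initially $1$. Consider a trial $(x,b)$.

- If no trial on $x$ has yet succeeded in any copy, declare success exactly when $\xi_x>(1-b)s_x$. Then multiply $s_x$ by $1-b$.
- Otherwise use an independent coin of bias $b$.

Given the past, the $\xi_x$ of the elements with no success so far are independent and uniform on $[0,s_x]$. So every trial has conditional success probability $b$, and the joint law of the copies is unchanged.

If no copy selects $x$, then $\xi_x\le\prod(1-b)\le\exp(-\Lambda_x)$, where the product is over the trials on $x$. On $\mathcal E$, the copies therefore cover $R=\{x:\xi_x>1/2\}$.

The set $R$ is a uniformly random subset of $T$. So $f(T)\le\mathbb Ef(R)+\mathbb Ef(T\setminus R)=2\,\mathbb Ef(R)$, as in [F09]. By monotonicity and subadditivity,
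$$\tfrac12f(T)\le\mathbb Ef(R)\le6\sum_iy_i\,\mathbb Ef(W_i)+\tfrac14f(T).$$
This proves (2).

Now take any finite list of $p$-diffuse sets that includes, for each $x$, the outcome of the single trial $(x,p)$. Consider the linear program
$$\max\ w(T)\quad\text{subject to}\quad w\ge0,\qquad\sum_x\Pr[x\in W_i]\,w_x\le\mathbb Ef(W_i)\ \ \text{for all }i.$$
The single-trial constraints say $w_x\le f(\{x\})$. By (2), every feasible dual solution has value at least $f(T)/24$. So the feasible $w$ with $w(T)\ge f(T)/24$ form a nonempty closed subset of the compact box $\prod_x[0,f(\{x\})]$. By the finite intersection property, one $w$ works for all $p$-diffuse sets. ∎

**Remark.** The order of $p$ is best possible. Take the standard set cover example: $T=\mathbb F_2^d\setminus\{0\}$, and $f(S)$ is the least number of sets $\{x:\langle a,x\rangle=1\}$ that cover $S$. Then $f(T)=d$. Sample at rate $p$ from such a set, with $a$ uniformly random. The sample has value at most $1$ and contains each $x$ with probability $p/2$. This forces $w(T)\le2/p$.

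## 5. The secretary algorithm

We assume that elements have distinct names that do not depend on the arrival order. If necessary, the algorithm creates such names by handing out a uniformly random permutation of $[n]$. The resulting naming is independent of the order, and we condition on it.

We first assume that a bound on singleton values is given.

**Proposition 6.** There are constants $c>0$ and $n_0$, and an algorithm taking $n\ge n_0$ and $\theta>0$ as input, whose output $W$ is always feasible. If $f(\{x\})\le\theta$ for every feasible singleton $\{x\}$, then
$$\mathbb Ef(W)\ge\frac{c}{\ln n}\,\mathrm{OPT}-\theta .$$

### 5.1 A reference process

Set
$$m=\lfloor n/3\rfloor,\qquad J=\lceil\log_2n\rceil,\qquad\ell=\lfloor m/J\rfloor,\qquad\beta=\frac1{128n},\qquad\theta_j=2^{-j}\theta .$$
For large $n$,
$$\beta\ell=\Omega(1/\ln n)\qquad\text{and}\qquad\beta\ell\le\frac1{384\ln n}.\tag{3}$$
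For $j\in[J]$, *phase* $j$ is the set of times $P_j=\{2m+(j-1)\ell+1,\dots,2m+j\ell\}$.

For each $m$-element set $S\subseteq N$, fix a feasible set $T(S)\subseteq S$ of maximum value, and weights $w^S$ on $T(S)$ from Lemma 5. Make both choices by a rule that depends only on the instance restricted to $S$. Define the weight classes
$$T_j(S)=\{x\in T(S):\theta_j<w^S_x\le2\theta_j\},\qquad j\in[J].$$

Let $\sigma$ be a uniformly random ordering of $N$. Write $A_t=\{\sigma_1,\dots,\sigma_t\}$, and call $S=A_m$ the *sample*. The reference process produces picks $Y_t\in N\cup\{\bot\}$, where $\bot$ means no pick. Outside the phases, $Y_t=\bot$.

Let $t\in P_j$, and suppose the joint law of $\sigma$ and $Y_{<t}=(Y_1,\dots,Y_{t-1})$ has been defined. Put
$$a_t(x)=\Pr[\sigma_t=x\mid A_t,Y_{<t}],\qquad B_t=\{x\in A_t:a_t(x)<\beta\}.$$
Here $A_t$ is an unordered set. We call the elements of $B_t$ *blocked*. Given $(\sigma,Y_{<t})$, let
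$$Y_t=x\quad\text{with probability }\beta,\text{ for each }x\in T_j(S)\setminus B_t,$$
and let $Y_t=\bot$ otherwise. Let $W\subseteq T(S)$ be the set of picked elements.

This process has three properties.

**(P1)** *Given $(\sigma_1,\dots,\sigma_t,Y_{\le t})$, the rest of the order is uniform.* This holds because the law of $Y_{\le t}$ given $\sigma$ depends only on $\sigma_1,\dots,\sigma_t$.

**(P2)** *A picked element is blocked at all later steps.* If $x$ occurs in $Y_{<t}$, then $x\in S$, so $a_t(x)=0$.

**(P3)** *The law of $(\sigma_1,\dots,\sigma_t,Y_{\le t})$ given $A_t=A$ is determined by $n$, $\theta$ and the instance restricted to $A$.* This follows by induction on $t$. Given $A_t=A$, the element $\sigma_t$ is uniform in $A$. Given also $\sigma_t=x$, by (P1) the earlier variables have their law conditional on $A_{t-1}=A\setminus\{x\}$. These laws determine $a_t$ and $B_t$, and hence the law of $Y_t$.

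### 5.2 Simulating it online

The reference process picks elements that have already passed. Nevertheless, an online algorithm can produce a set with the same law.

The algorithm records $\widehat Y_t=x$ if it accepts $x$ at time $t$, and $\widehat Y_t=\bot$ if it rejects. It rejects everything outside the phases. Suppose $x$ arrives at a time $t$ in a phase, the arrived set including $x$ is $A$, and the record so far is $y$. The algorithm accepts $x$ with probability
$$\frac{\Pr[Y_t=x\mid A_t=A,\ Y_{<t}=y]}{\Pr[\sigma_t=x\mid A_t=A,\ Y_{<t}=y]},\tag{4}$$
where both probabilities refer to the reference process. It rejects if the ratio is undefined.

By (P3), the algorithm can evaluate (4) from what it has seen. The numerator is at most $\beta$, and it is zero whenever the denominator is less than $\beta$. So (4) is at most $1$.

**Lemma 7.** Let $\widehat A_t$ be the set of the first $t$ real arrivals. For every $t$, the pairs $(\widehat A_t,\widehat Y_{\le t})$ and $(A_t,Y_{\le t})$ have the same law.

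*Proof.* We use induction on $t$; the case $t=0$ is trivial. In both processes, given the pair at time $t-1$, the next arrival is uniform among the remaining elements. For the reference process this is (P1). So the triple consisting of the arrived set at time $t$, the record before time $t$, and the $t$-th arrival has the same law in both processes.

Outside the phases there is nothing more to prove. In a phase, condition on the first two entries of the triple being $(A,y)$. The algorithm records $x$ with probability $a_t(x)$ times (4). This equals $\Pr[Y_t=x\mid A_t=A,Y_{<t}=y]$. ∎

The algorithm's output therefore has the law of $W$. In particular, it is feasible. From now on we work only with the reference process.

### 5.3 Few elements are blocked

We write $H$ for entropy, $I$ for mutual information, $D$ for relative entropy and $h$ for binary entropy, all with natural logarithms. Besides the chain rule, Pinsker's inequality and joint convexity of $D$, we use three standard facts:

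- $\ln\binom tm\ge t\,h(m/t)-\ln(t+1)$.
- $D(\mu\|\nu)\ge\sum_x\big(\sqrt{\mu(x)}-\sqrt{\nu(x)}\big)^2$.
- $I(U;V\mid Z)\le\mathbb E\,D\big(\mathrm{law}(V\mid U,Z)\,\|\,\nu_Z\big)$ for any distributions $\nu_Z$ that depend only on $Z$.

An element can be blocked for two reasons. The record may suggest that it lies in the sample, which costs entropy. Or the record may reveal something about the order of the elements outside the sample. Information of the second kind can only come from earlier blocking, and we show that this feedback is a contraction.

**Lemma 8.** For every $\tau$ with $2m<\tau\le2m+J\ell$,
$$\sum_{t=2m+1}^{\tau}\mathbb E|B_t|\le16\sum_{t=2m+1}^{\tau}\big(H(Y_{<t})+\ln(n+1)\big).$$

*Proof.* For $x\in A_t$, let $q_t(x)=\Pr[x\notin S\mid A_t,Y_{<t}]$. Then $\sum_{x\in A_t}q_t(x)=t-m$. Also let
$$\delta_t=I(\sigma_t;Y_{<t}\mid S,A_t).$$

*Step 1: elements with $q_t(x)<1/4$.* The average of $q_t$ over $A_t$ is $\bar q=1-m/t>1/2$. Therefore
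$$\sum_{x\in A_t}D\big(\mathrm{Ber}(q_t(x))\,\|\,\mathrm{Ber}(\bar q)\big)=t\,h(m/t)-\sum_{x\in A_t}h(q_t(x)).\tag{5}$$
Given $A_t$, the sample is a uniform $m$-subset of $A_t$. By subadditivity of entropy,
$$\mathbb E\sum_{x\in A_t}h(q_t(x))\ge H(S\mid A_t,Y_{<t})\ge\ln\binom tm-H(Y_{<t}).$$
So (5) has expectation at most $H(Y_{<t})+\ln(n+1)$. By Pinsker's inequality, each $x$ with $q_t(x)<1/4$ contributes at least $1/8$ to the left side of (5). The expected number of such elements is thus at most $8\big(H(Y_{<t})+\ln(n+1)\big)$.

*Step 2: blocked elements with $q_t(x)\ge1/4$.* Given $(S,A_t)$, the element $\sigma_t$ is uniform in $A_t\setminus S$. Thus
$$\delta_t=\mathbb E\,D\big(\mathrm{law}(\sigma_t\mid S,A_t,Y_{<t})\,\|\,\mathrm{Unif}(A_t\setminus S)\big).$$
Average both arguments over $S$, conditionally on $(A_t,Y_{<t})$. The first becomes $a_t$, and the second becomes $\bar a_t=q_t/(t-m)$. By joint convexity,
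$$\delta_t\ge\mathbb E\,D(a_t\|\bar a_t)\ge\mathbb E\sum_{x\in A_t}\Big(\sqrt{a_t(x)}-\sqrt{\bar a_t(x)}\Big)^2 .$$
A blocked $x$ with $q_t(x)\ge1/4$ has $a_t(x)\le1/(16n)$ and $\bar a_t(x)\ge1/(4n)$. It contributes at least $1/(16n)$ to the sum. Together with Step 1, this gives
$$\mathbb E|B_t|\le8\big(H(Y_{<t})+\ln(n+1)\big)+16n\,\delta_t.\tag{6}$$

*Step 3: bounding $\sum_t\delta_t$.* Let $\Phi_t=I(A_t;Y_{\le t}\mid S)$, so that $\Phi_{2m}=0$ and $\Phi_\tau\ge0$. By (P1), $\sigma_t$ is independent of $Y_{<t}$ given $(S,A_{t-1})$. Also, the pairs $(A_{t-1},\sigma_t)$ and $(A_t,\sigma_t)$ determine each other. The chain rule now gives
$$\Phi_{t-1}=I(A_t,\sigma_t;Y_{<t}\mid S)=I(A_t;Y_{<t}\mid S)+\delta_t,$$
$$\Phi_t=I(A_t;Y_{<t}\mid S)+I(A_t;Y_t\mid S,Y_{<t}).$$
Subtracting and summing over $2m<t\le\tau$,
$$\sum_t\delta_t\le\sum_tI(A_t;Y_t\mid S,Y_{<t}).\tag{7}$$

For $t\in P_j$, let $\nu_S$ be the law that $Y_t$ would have if nothing were blocked. It gives mass $\beta$ to each element of $T_j(S)$, and mass $u=1-\beta|T_j(S)|\ge1/2$ to $\bot$.

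The law of $Y_t$ given $(S,A_t,Y_{<t})$ arises from $\nu_S$ by moving the mass $\varepsilon=\beta|T_j(S)\cap B_t|$ of the blocked elements to $\bot$. Its relative entropy with respect to $\nu_S$ is
$$(u+\varepsilon)\ln(1+\varepsilon/u)\le\varepsilon/u\le2\beta|B_t|.$$
Hence $I(A_t;Y_t\mid S,Y_{<t})\le2\beta\,\mathbb E|B_t|$. By (7),
$$16n\sum_t\delta_t\le32n\beta\sum_t\mathbb E|B_t|=\tfrac14\sum_t\mathbb E|B_t|.$$
Sum (6) over $t$ and rearrange. ∎

### 5.4 Proof of Proposition 6

Feasibility follows from Lemma 7. Assume now that $\theta$ bounds the values of all feasible singletons. Define
$$k_j=\mathbb E|T_j(S)|,\qquad K_j=\sum_{i\le j}k_i,\qquad b_j=\frac1\ell\sum_{t\in P_j}\mathbb E|B_t|,\qquad\Gamma=\sum_{j=1}^J\theta_jk_j .$$

**The sample carries enough weight.** Since $4m\ge n$, we can cover $N$ by four dependent random sets, each of which is a uniform $m$-subset. Intersect an optimal set with each of them. Subadditivity and downward closure give $\mathbb Ef(T(S))\ge\mathrm{OPT}/4$. By Lemma 5, $\mathbb E\,w^S(T(S))\ge\mathrm{OPT}/96$.

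All weights are at most $\theta=2\theta_1$. So an element of $T(S)$ that lies in no class has weight at most $\theta_J\le\theta/n$. Therefore
$$2\Gamma+\theta\ge\mathrm{OPT}/96.\tag{8}$$

**The picks are diffuse.** Condition on $S$, and regard $\sigma$ as auxiliary randomness. A step $t\in P_j$ can be carried out by trials. Go through $T_j(S)\setminus B_t$ in a fixed order, give the $i$-th element bias $\beta/(1-(i-1)\beta)\le2\beta$, and stop at the first success. Each of these elements is then picked with probability exactly $\beta$. By (P2), none of them was picked earlier.

Each element is tried in at most one phase, so by (3) its load is at most $2\beta\ell\le1/\ln n$. Thus, given $S$, the set $W$ is a $(1/\ln n)$-diffuse subset of $T(S)$. Lemma 5 gives
$$\mathbb Ef(W)\ge\mathbb E\,w^S(W)\ge\sum_j\theta_j\sum_{t\in P_j}\beta\,\mathbb E|T_j(S)\setminus B_t|\ge\beta\ell\Big(\Gamma-\sum_j\theta_jb_j\Big).\tag{9}$$

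**Blocking costs little.** For $t\in P_i$ we have $\Pr[Y_t\ne\bot]\le\beta k_i$. Bound $H(Y_t)$ by its cross-entropy against the distribution with mass $n^{-2}$ on each element and $1-1/n$ on $\bot$. This gives
$$H(Y_t)\le2\beta k_i\ln n+2/n.$$
Summing and using (3), for every $t\in P_j$ and large $n$,
$$H(Y_{<t})+\ln(n+1)\le\frac{K_j}{192}+2+\ln(n+1)\le\frac{K_j}{192}+2\ln n .$$
Apply Lemma 8 with $\tau$ equal to the last time in $P_j$. We obtain
$$b_j\le\frac1{12}\sum_{i\le j}K_i+32j\ln n .$$
Using $\sum_{j\ge i}\theta_j\le2\theta_i$ twice,
$$\sum_j\theta_j\sum_{i\le j}K_i\le2\sum_i\theta_iK_i\le4\Gamma .$$
Also $\sum_jj\theta_j\le2\theta$. Hence $\sum_j\theta_jb_j\le\Gamma/3+64\,\theta\ln n$.

Substituting this in (9), and then using (8) and (3),
$$\mathbb Ef(W)\ge\beta\ell\Big(\frac{\mathrm{OPT}}{288}-\frac\theta3-64\,\theta\ln n\Big)\ge\frac{\beta\ell}{288}\,\mathrm{OPT}-\theta .$$
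Since $\beta\ell=\Omega(1/\ln n)$, the proposition follows. ∎

### 5.5 Proof of Theorem 2

We may assume $\mathrm{OPT}>0$. Let $\{x^*\}$ be a feasible singleton of maximum value $v^*$. Subadditivity gives $\mathrm{OPT}\le nv^*$. The algorithm runs one of two rules, each with probability $1/2$.

*Rule 1* is the classical secretary rule on singleton values. Infeasible singletons count as zero and are never accepted. This rule earns at least $v^*/e$ in expectation, which already suffices for bounded $n$.

*Rule 2* rejects the first $\lceil n/2\rceil$ elements and lets $\theta$ be the largest value of a feasible singleton among them. If there is one of positive value and $\lfloor n/2\rfloor\ge n_0$, it runs the algorithm of Proposition 6 on the set $N'$ of the remaining $\lfloor n/2\rfloor$ elements. Given the rejected elements, $N'$ arrives in uniformly random order.

With probability at least $1/2$, the element $x^*$ is among the rejected ones. Condition on this event, and let $G$ be the conditional expected value of Rule 2. Then $\theta=v^*$, and $N'$ is a uniform $\lfloor n/2\rfloor$-subset of $N\setminus\{x^*\}$. Two such subsets can be coupled so that they cover $N\setminus\{x^*\}$. By subadditivity, the expected optimum within $N'$ is at least $(\mathrm{OPT}-v^*)/2$. For large $n$, Proposition 6 gives
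$$G\ge\frac{c}{2\ln n}(\mathrm{OPT}-v^*)-v^* .$$
Hence $\mathrm{OPT}=O(\log n)\cdot(G+v^*)$. The algorithm earns at least $v^*/(2e)+G/4$ in expectation, so it is $O(\log n)$-competitive. ∎
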